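\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}

\title{Transition densities of stochastic recursions with singular noise\\
and a necessary and sufficient condition\\ for absolute regularity of GARCH processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a H\"ormander-type theorem for stochastic recursions whose noise has no density: positive Hausdorff dimension suffices, provided that Lie brackets of high order are non-degenerate. It follows that a stationary GARCH process of any order is exponentially $\beta$-mixing whenever some Cartesian power of the noise law has positive dimension. Under a logarithmic moment condition, automatic if the last GARCH coefficient is positive, this is also necessary for $\beta$-mixing. A non-degenerate GARCH(1,1) process with positive coefficients and discrete noise is not even strongly mixing.
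\end{abstract}

\noindent{\em MSClassification 2020:} 60 J 05; 60 G 10; 62 M 10; 28 A 80; 42 B 20.

\section{Transition densities of stochastic recursions}

Let $\xi_1,\xi_2,\ldots$ be i.i.d.\ real random variables and let $f:\R^m\times\R\to\R^m$ be a Borel map. We study the Markov chain
\begin{equation}\label{rec}
Y_j=f(Y_{j-1},\xi_j),
\end{equation}
with transition probabilities $P^n(x,\cdot)$. For $z=(z_1,z_2,\ldots)$ put $\Phi_0(x,z)=x$ and $\Phi_j(x,z)=f(\Phi_{j-1}(x,z),z_j)$. We suppose throughout that, for some open interval $J$,
\begin{equation}\label{an}
f\text{ is real-analytic and $D_xf$ is invertible on }\R^m\times J.
\end{equation}
Proofs of mixing usually rest on the following local minorization.

\medskip\noindent
{\bf (M)} For every $x_0$ there are $n$, $c>0$ and open sets $U\ni x_0$, $V\neq\emptyset$ such that $P^n(x,\cdot)\ge c\,\mathrm{Leb}(\cdot\cap V)$ for all $x\in U$.
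\medskip

If the noise has a density, bounds of this kind follow from controllability by a change of variables, see \cite{Mok} and \cite[Chapter 7]{MT}. The mixing theorems for GARCH processes that we know of, such as \cite{BDM,BFS,CC,DN,FZ}, all require an absolutely continuous component of the noise. Jakubowski and Szewczak \cite{JS} pointed out that a result covering all GARCH(1,1) processes is lacking, and designed their central limit theorem so as to avoid mixing. We take up this question in Section 3.

The dimension $\dim\nu$ of a measure will mean the least Hausdorff dimension of a Borel set carrying $\nu$. For $I\subset\N$ let $\mu_I$ be the law of $\sum_{i\in I}\epsilon_i2^{-i}$, where the $\epsilon_i$ are independent fair bits. Its dimension is the lower density of $I$.

For singular noise, controllability does not give (M). Take $f(x,z)=x/2+z$ and noise law $\mu_I$, where $I$ has density one and arbitrarily long gaps. If $I$ misses $(a,a+b]$, then $Y_n-2^{-n}Y_0$ lies within $2^{1-a-b}$ of $2^{-a-n}\Z$. Hence every $P^n(x,\cdot)$ is singular, although the noise has dimension one.

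What is missing in this example is non-commutativity. Write $\partial_j=\partial/\partial z_j$ and define
\[
W_j(x,z)=(D_x\Phi_j)^{-1}\partial_j\Phi_j,\qquad
B_{\bj}(x,z)=\partial_{j_1}\cdots\partial_{j_{k-1}}W_{j_k}(x,z),
\]
where $\bj=(j_1<\dots<j_k)$. The vector $W_j$ depends only on $x,z_1,\ldots,z_j$, and by the chain rule
\begin{equation}\label{fact}
\partial_j\Phi_n=D_x\Phi_n\,W_j,\qquad j\le n.
\end{equation}
As a vector field in $x$, $B_{\bj}$ is the Lie bracket $[W_{j_1},[\ldots,[W_{j_{k-1}},W_{j_k}]]]$, although we shall not use this fact.

Given $k$ and $d$, a {\em block} is a sequence $T_1<\dots<T_k$ of $d$-element subsets of $\N$. Its {\em transversals} are the tuples $\bj\in T_1\times\dots\times T_k$.

\medskip\noindent
{\bf H$(k,d)$} For all $x\in\R^m$ and $p\in\R^m\setminus\{0\}$ there is a block such that, for each of its transversals $\bj$, the function $\langle p,B_{\bj}(x,\cdot)\rangle$ does not vanish identically on $J^{j_k}$.
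\medskip

Thus H$(k,1)$ says that the brackets of length $k$ span $\R^m$ at every point.

\begin{theorem}\label{ThMain}
For every $s\in(0,1)$ there is an integer $k=k(s)=O(s^{-1}\ln(2/s))$ with the following property. Let the law of $\xi_1$ dominate a positive multiple of a non-atomic probability $\mu$ on $J$, and let
\[\dim\mu^{\otimes d}>sd\]
for some $d\ge1$. If $f$ satisfies (\ref{an}) and {\rm H}$(k,d)$, then {\rm (M)} holds.
\end{theorem}

The proof occupies the rest of this section. Three auxiliary results are collected in the Appendix.

\begin{remark}
Vector fields like $W_j$ come from discrete-time control theory \cite{JaSo}, and (\ref{fact}) is the factorization used in Malliavin's proof of H\"ormander's theorem. In place of integration by parts we use Bourgain's sum-product estimate \cite{Bou}, in the form due to Orponen, de Saxc\'e and Shmerkin \cite{OSS}. The closest results known to us concern growth and smoothing at positive dimension in $SU(2)$ and in perfect Lie groups \cite{LS,HS}. No group is involved here, and the group behind GARCH(1,1) is solvable.
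\end{remark}

We first fix the constants:
\[
K=7/s,\quad k_0=\lfloor 2/s\rfloor+1,\quad \eta=\frac1{2Kk_0},\quad
k_1=\lceil 2K\ln(4/\eta)\rceil,\quad k=k_0+k_1 .
\]
The points at which the lower local dimension of $\mu^{\otimes d}$ is at most $sd$ form a set of dimension at most $sd$ (see \cite[Chapters 2 and 10]{Fal}). So there are $t_0>0$ and a Borel set $S\subset J^d$ of positive $\mu^{\otimes d}$-measure on which $\prod_i\mu[z_i-t,z_i+t]\le t^{sd}$ for all $t\le t_0$. In particular,
\begin{equation}\label{star}
\min_{i\le d}\mu[z_i-t,z_i+t]\le t^s,\qquad z\in S,\ 0<t\le t_0 .
\end{equation}
A {\em box} is a product of compact intervals with dyadic rational endpoints. A law is {\em admissible} if it is the normalized restriction of $\mu^{\otimes d}$ to the intersection of $S$ with a box.

\begin{lemma}\label{LemOsc}
For every $M>0$ there is $N=N(s,m,M)$ with the following property. Let $Q\subset J^n$ be a box and fix $N$ successive blocks in $\{1,\ldots,n\}$. Let $\zeta$ be a random point of $Q$. Suppose that its $kN$ subvectors indexed by the sets of these blocks have admissible laws and are independent of one another and of the remaining coordinates.

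Let $|\theta|=1$ and put $\phi(z)=\langle\theta,\Phi_n(x,z)\rangle$, $p(z)=(D_x\Phi_n(x,z))^{\top}\theta$. If, for some $\gamma>0$ and all transversals $\bj$ of the $N$ blocks,
\begin{equation}\label{nondeg}
|\langle p(z'),B_{\bj}(x,z)\rangle|\ge\gamma,\qquad z,z'\in Q,
\end{equation}
then
\[|\E e^{iR\phi(\zeta)}|\le CR^{-M},\qquad R\ge1.\]
For fixed $\gamma$, the constant $C$ is uniform in $\theta$ and in $x$ from a compact set.
\end{lemma}

\noindent{\sc Proof.}
We may take $R$ large. Constants $C$ are independent of $R$ and of the values of any coordinates that we fix.

\smallskip
{\em Step 1. Choice of scales.} An {\em $\varepsilon$-cell of size $r$} is a law on $\R^d$ under which all coordinates but one are constant, and the remaining one equals $o+ru$. Here $o$ is a constant, $u\in[0,1]$, and
\begin{equation}\label{cell}
\bP(u\in I)\le 3|I|^{s/2}\quad\text{for all intervals $I$ with }|I|\ge\varepsilon .
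\end{equation}
By Lemma \ref{LemCell}, an admissible law is a mixture of $\varepsilon$-cells with sizes in $[\varepsilon^K,\varepsilon]$, plus a remainder of mass at most $C\varepsilon$.

We decompose the $k$ laws of one block in the order $a=k,k-1,\ldots,1$, and write the sizes as $R^{-e_a}$. For $a>k_1$ we take $\varepsilon=R^{-\eta}$, so that $e_a\in[\eta,K\eta]$. The number
\[b=1-\eta/4-(\text{sum of the exponents chosen so far})\]
then lies in $[1/4,1]$. For each $a\le k_1$ we take $\varepsilon=R^{-b/(2K)}$ with the current value of $b$. This gives $e_a\in[b/(2K),b/2]$, so $b$ is multiplied by a factor between $1/2$ and $1-1/(2K)$. At the end $0\le b\le\eta/4$, that is,
\begin{equation}\label{tuned}
R^{\eta/4}\le R^{1-e_1-\dots-e_k}\le R^{\eta/2}.
\end{equation}
Every $\varepsilon$ used is at most $R^{-c_0}$, where $c_0=\min(\eta,2^{-k_1}/(8K))$. The law of a block is therefore a mixture of products of cells satisfying (\ref{tuned}), plus a remainder of mass at most $CR^{-c_0}$.

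Multiply out these decompositions over the $N$ blocks. The terms with more than $N/2$ remainders have total mass at most $CR^{-c_0N/2}$, which is acceptable if $N\ge 2M/c_0$. Let $L=L(s,m,M)$ be an integer to be chosen in Step 3. If $N$ is large enough, each other term has $L$ blocks whose vectors $(e_a)\in[0,1]^k$ lie in one cube of side $\eta/(2k)$. We fix all coordinates outside these blocks.

It remains to estimate $\mathcal I=\E e^{iR\phi}$ when the only random coordinates are independent variables
\[\zeta_{l,a}=o_{l,a}+r_{l,a}u_{l,a},\qquad l\le L,\ a\le k,\]
as in (\ref{cell}). Their positions $j(l,a)$ increase lexicographically and form a transversal for each $l$. Put $r_a=\max_l r_{l,a}$. By (\ref{tuned}) and the choice of the cube, $Rr_1\cdots r_k\le R^{\eta}$. Since $r_k\le R^{-\eta}$,
\begin{equation}\label{lin}
Rr_1\cdots r_{k-1}r_k^2\le1 .
\end{equation}

{\em Step 2. Linearization.} Group the variables into vectors $\zeta_a=(\zeta_{l,a})_{l\le L}$. For $a<k$ take independent copies $\zeta_a^0,\zeta_a^1$. For $v\in\{0,1\}^{k-1}$ write $\zeta^v=(\zeta_1^{v_1},\ldots,\zeta_{k-1}^{v_{k-1}})$. Lemma \ref{LemBox} and Jensen's inequality give
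\[
|\mathcal I|^{2^{k-1}}\le\E e^{iR\Psi(\zeta_k)},\qquad
\Psi(y)=\sum_v(-1)^{|v|}\phi(\zeta^v,y).
\]
Being an iterated difference, each derivative of $\Psi$ is $O(r_1\cdots r_{k-1})$. With $o=(o_{l,k})_l$ and $u=(u_{l,k})_l$, write
\[
R\Psi(\zeta_k)=R\Psi(o)+\sum_{l\le L}t_lu_{l,k}+\mathcal E(u),\qquad
t_l=Rr_{l,k}\frac{\partial\Psi}{\partial y_l}(o).
\]
By (\ref{lin}), $\mathcal E$ and its derivatives up to order $L+1$ are bounded by $C$ on $[0,1]^L$. So $e^{i\mathcal E}$ extends to a $2\pi$-periodic function whose Fourier coefficients are at most $C(1+|h|)^{-L-1}$, $h\in\Z^L$. Let $\chi_l$ be the characteristic function of $u_{l,k}$. Integrating the Fourier series with respect to $u$, we get
\begin{equation}\label{prod}
|\mathcal I|^{2^{k-1}}\le C\sup_{h\in\Z^L}\E\prod_{l\le L}|\chi_l(t_l+h_l)|.
\end{equation}

{\em Step 3. Separation of the blocks.} By (\ref{fact}), with $x$ omitted from the notation,
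\[
t_l=Rr_{l,k}\sum_v(-1)^{|v|}\big\langle p(\zeta^v,o),W_{j(l,k)}(\zeta^v,o)\big\rangle .
\]
The blocks after the $l$-th enter only through the $2^{k-1}$ vectors $p(\zeta^v,o)$. We remove this dependence by a union bound, whose cost as a power of $R$ does not depend on $L$.

Choose a $1/R$-net $\mathcal N\subset p(Q)$ with at most $CR^m$ points. For a family $q=(q_v)$ of points of $\mathcal N$, define $t_l(q)$ by replacing $p(\zeta^v,o)$ with $q_v$. For each outcome, some $q$ satisfies $|t_l-t_l(q)|\le CR^{-\eta}$ for all $l$. As $\chi_l$ is 1-Lipschitz, the expectation in (\ref{prod}) is at most
\begin{equation}\label{union}
\sum_q\E\prod_{l\le L}\big(|\chi_l(t_l(q)+h_l)|+CR^{-\eta}\big).
\end{equation}
Now $t_l(q)$ is measurable with respect to $\mathcal G_l=\sigma(\zeta^0_{l',a},\zeta^1_{l',a}:l'\le l,\ a<k)$. In Step 4 we find $\tau_1\in(0,\eta]$, depending only on $s$, such that uniformly in $q$ and $h$
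\begin{equation}\label{one}
\E\big(|\chi_l(t_l(q)+h_l)|^2\,\big|\,\mathcal G_{l-1}\big)\le CR^{-2\tau_1}.
\end{equation}
Successive conditioning then bounds (\ref{union}) by $CR^{m2^{k-1}-L\tau_1}$. The choice $L=\lceil2^{k-1}(m+M)/\tau_1\rceil$ gives $|\mathcal I|\le CR^{-M}$.

\smallskip
{\em Step 4. Proof of (\ref{one}).} We work conditionally on $\mathcal G_{l-1}$. Write $|\chi_l(t)|^2=\E e^{itw_k}$, where $w_k$ is the difference of two fresh copies of $u_{l,k}$. Fix $w_k$ and the $\zeta^1_{l,a}$, and regard $t_l(q)$ as a function of $y_a=\zeta^0_{l,a}$, $a<k$. A term with $v_a=1$ does not depend on $y_a$. The term with $v=0$ is $Rr_{l,k}G(y)$, where $G=\langle q_0,W_{j(l,k)}\rangle$. By Lemma \ref{LemBox} and Jensen's inequality, the $2^{k-1}$-th power of the left side of (\ref{one}) is at most
\begin{equation}\label{last}
\E\exp\big(i\rho\,w_1\cdots w_k\,\overline G(y,y')\big).
\end{equation}
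Here $y'$ is an independent copy of $y$, $w_a=(y_a-y'_a)/r_{l,a}$ for $a<k$, and
\[\rho=Rr_{l,1}\cdots r_{l,k}\in[R^{\eta/4},R^{\eta/2}].\]
The function $\overline G(y,y')$ is the mean of the mixed derivative $\partial^{k-1}G/\partial y_1\cdots\partial y_{k-1}$ over the rectangle with corners $y,y'$. It is bounded and Lipschitz. By (\ref{nondeg}) that derivative has constant sign, so $|\overline G|\ge\gamma$. Each $w_a$ inherits (\ref{cell}).

Inside $\overline G$, replace $y_a$ and $y_a'$ by $o_{l,a}$ for $k_1<a<k$. This changes the phase by at most $C\rho R^{-\eta}\le CR^{-\eta/2}$. Next condition on $y_a,y'_a$ for $a\le k_1$. By (\ref{cell}), outside an event of probability $C(R^{-c_0}+R^{-\eta/(8k)})^{s/2}$ we have $|w_a|\ge R^{-\eta/(8k)}$ for all these $a$. The phase is then
\[t\,w_{k_1+1}\cdots w_k,\qquad \gamma R^{\eta/8}\le|t|\le CR^{\eta/2}.\]
These $k_0$ factors satisfy (\ref{cell}) with $\varepsilon=R^{-\eta}\le1/|t|$. Theorem \ref{ThB} bounds the conditional expectation by $CR^{-\tau\eta/8}$. Hence (\ref{last}) is at most $CR^{-c}$ with $c=c(s)>0$, and (\ref{one}) follows. $\Box$

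\medskip
\noindent{\sc Proof of Theorem \ref{ThMain}.}
Fix $x_0$, and take $N$ from Lemma \ref{LemOsc} for $M=m+1$. We construct a finite sequence $z^*$ together with successive blocks. Call a block {\em good for $p$} if $\langle p,B_{\bj}(x_0,z^*)\rangle\ne0$ for all its transversals.

Suppose $z_1^*,\ldots,z_t^*$ have been chosen, and let $p\neq0$. For $j>t$,
\[W_j(x_0,z)=(D_x\Phi_t)^{-1}W_{j-t}\big(\Phi_t(x_0,z),(z_{t+1},z_{t+2},\ldots)\big).\]
So H$(k,d)$ provides a block after $t$ for which none of the functions $\langle p,B_{\bj}\rangle$ of $z_{t+1},z_{t+2},\ldots$ vanishes identically. They are analytic and $\mu$ is non-atomic, so by Fubini's theorem they are non-zero almost everywhere for the product of copies of $\mu$. We can therefore continue $z^*$ so that the new block is good for $p$, its $k$ subvectors lie in the support of $\mu^{\otimes d}|_S$, and all new coordinates lie in $J\cap\operatorname{supp}\mu$.

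The vectors $p$ for which none of the appended blocks is good form an algebraic set. While this set differs from $\{0\}$, one more block makes it strictly smaller. A strictly decreasing sequence of algebraic sets is finite, so we reach $\{0\}$. Repeating the procedure $N$ times gives $z^*\in J^n$ for which every $p\ne0$ has at least $N$ good blocks.

By compactness of the unit sphere and continuity, there are $\gamma>0$, a compact neighbourhood $U_0$ of $x_0$ and a box $Q$ with $z^*$ in its interior such that, for each unit $\theta$ and $x\in U_0$, some $N$ blocks satisfy (\ref{nondeg}). Let $\zeta$ have the law $\mu^{\otimes n}$, conditioned to lie in $Q$ and to have all subvectors of all blocks in $S$. By Lemma \ref{LemOsc},
\[|\E e^{i\langle\theta,\Phi_n(x,\zeta)\rangle}|\le C(1+|\theta|)^{-m-1},\qquad\theta\in\R^m,\ x\in U_0.\]
By Fourier inversion, $\Phi_n(x,\zeta)$ has a density $g(x,y)$ that is jointly continuous in $(x,y)$. Moreover $P^n(x,dy)\ge c\,g(x,y)\,dy$. Since $g(x_0,y_0)>0$ for some $y_0$, (M) follows. $\Box$

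\section{A consequence: geometric ergodicity of contracting recursions}

Write $\|\nu-\nu'\|=\sup_A|\nu(A)-\nu'(A)|$. Contraction alone gives only weak convergence of $P^n(x,\cdot)$. Together with Theorem \ref{ThMain} it gives convergence in this norm.

\begin{theorem}\label{ThErg}
Let the assumptions of Theorem \ref{ThMain} hold. Suppose that, for some $\kappa\in(0,1]$ and $\vartheta<1$, the chain has a stationary law $\pi$ with a finite moment of order $\kappa$, and
\begin{equation}\label{contr}
\E|\Phi_n(x,\xi)-\Phi_n(y,\xi)|^\kappa\le C\vartheta^n|x-y|^\kappa\quad\text{for all }x,y,n.
\end{equation}
Then $\|P^n(x,\cdot)-\pi\|\le C_1(1+|x|^\kappa)\vartheta_1^n$ for some $C_1$ and $\vartheta_1<1$.
\end{theorem}

In particular, the example of Section 1 depends on the map being exactly linear.

\begin{corollary}\label{CorAR}
Let $g:\R\to\R$ be real-analytic and not affine, with $0<|g'|\le\vartheta<1$. Let $\xi_1$ have a law of positive dimension and a finite moment of some order $\kappa\in(0,1]$. Then the conclusion of Theorem \ref{ThErg} holds for $Y_j=g(Y_{j-1})+\xi_j$.
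\end{corollary}

\noindent{\sc Proof of Theorem \ref{ThErg}.}
We use Harris' theorem in the following form \cite{HM}. Suppose a kernel $\Pi$ satisfies $\Pi V\le V/2+b$ for a function $V\ge0$ and $b>0$, and that the measures $\Pi(x,\cdot)$ with $V(x)\le5b$ have a common non-zero minorant. Then $\Pi$ has a unique stationary law $\pi$, and $\|\Pi^n(x,\cdot)-\pi\|\le C_1(1+V(x))\vartheta_1^n$ with $\vartheta_1<1$.

Take $V(x)=|x|^\kappa$. Comparison with the stationary chain through (\ref{contr}) gives $P^nV\le C\vartheta^nV+b$, with $b>0$ independent of $n$. Apply (M) at a point of $\operatorname{supp}\pi$ to obtain $U$ and a number of steps $n_0$. The same comparison shows that $P^n(x,U)\ge\pi(U)/2>0$ on $\{V\le5b\}$ for large $n$. So $\Pi=P^{n+n_0}$ satisfies both conditions for large $n$. Finally, $\|P^n(x,\cdot)-\pi\|$ is non-increasing in $n$. $\Box$

\medskip
\noindent{\sc Proof of Corollary \ref{CorAR}.}
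Uniform contraction gives $\pi$ and (\ref{contr}). The non-atomic part of the noise law has positive dimension, so only H$(k,1)$ needs checking. Put $B_k=B_{(1,\ldots,k)}$ and let primes denote derivatives in $x$. Then
\[B_1=1/g',\qquad B_{k+1}(x,z)=B_k'\big(g(x)+z_1,(z_2,\ldots)\big)/g'(x).\]
It suffices to show that $B_k'\not\equiv0$ for all $k$. This is true for $k=1$. If $B'_k\not\equiv0$ and $B_{k+1}'\equiv0$, then $B_k''(y)+B_k'(y)(1/g')'(x)=0$ for all $x,y$. Hence $1/g'$ is affine. Having no zeros, it is constant, a contradiction. $\Box$

\section{Another consequence: a mixing criterion for GARCH processes}

Let $\{Z_j\}_{j\in\Z}$ be i.i.d., with $\E Z_j=0$, $\E Z_j^2=1$ and $Z_j^2$ non-constant. We consider a strictly stationary solution of
\[
X_j=\sigma_jZ_j,\qquad
\sigma_j^2=\omega+\sum_{i=1}^r\big(\lambda_iX_{j-i}^2+\delta_i\sigma_{j-i}^2\big),
\]
where $\omega>0$, $\lambda_i,\delta_i\ge0$, $\sum_i\lambda_i>0$ and $\lambda_r+\delta_r>0$. Since coefficients may vanish, all orders $(p,q)$ are covered. We do not assume that $X_j$ has finite variance, so the critical case studied in \cite{JS} is included.

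The coefficient of absolute regularity $\beta(n)$ is the distance $\|\cdot\|$ between the joint law of $(X_j)_{j\le0}$ and $(X_j)_{j\ge n}$ and the product of their laws. The strong mixing coefficient $\alpha(n)$ is the supremum of $|\bP(A\cap B)-\bP(A)\bP(B)|$ over events $A$ and $B$ determined by these two sequences. One has $2\alpha(n)\le\beta(n)\le1$ and $\alpha(n)\le1/4$.

Call a law $\nu$ on $\R$ {\em thick} if $\dim\nu^{\otimes d}>0$ for some $d\ge1$.

\begin{theorem}\label{ThGarch}
{\rm (i)} If the law of $Z_1^2$ is thick, then $\beta(n)\le C\vartheta^n$ for some $C$ and $\vartheta<1$. The same holds for the process $\{(X_j,\sigma_j)\}$.

{\rm (ii)} If the law of $Z_1^2$ is not thick and
\begin{equation}\label{log}
\E\ln(\lambda_rZ_1^2+\delta_r)>-\infty,
\end{equation}
then $\beta(n)=1$ for all $n\ge1$.

In particular, if $\delta_r>0$, then $\{X_j\}$ is absolutely regular if and only if the law of $Z_1^2$ is thick, and the rate is then exponential.
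\end{theorem}

For discrete noise and $r=1$, strong mixing fails as well.

\begin{theorem}\label{ThDisc}
Let $r=1$, let $Z_1$ be discrete and let $\lambda_1Z_1^2+\delta_1>0$ a.s. Then $\alpha(n)=1/4$ for all $n\ge1$.
\end{theorem}

\begin{remark}
The criterion involves neither the order nor the coefficients. Every law with an absolutely continuous component is thick, wherever that component is located, and so is the Cantor distribution. The law $\mu_I$ is thick exactly when $I$ has positive lower density.

The Cartesian powers cannot be omitted. If $I$ and $I^c$ both have lower density zero, then $(\mu_I+\mu_{I^c})/2$ has dimension zero. It is nevertheless thick, because $\mu_I*\mu_{I^c}$ is the uniform law.
\end{remark}

\begin{remark}
Theorem \ref{ThDisc} applies to the example of \cite{JS} with $Z_1\in\{0,\pm\sqrt2\}$, for $0<\lambda_1<1$ and $\delta_1=1-\lambda_1$. Their central limit theorem therefore covers processes that are not strongly mixing. In the classical examples of Andrews \cite{And}, the past can be read off from the present value. Theorem \ref{ThDisc} needs no such separation. Its proof adapts the fact that actions of amenable groups are not strongly ergodic \cite{Sch}.
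\end{remark}

\begin{remark}
Some condition like (\ref{log}) is needed in (ii): an ARCH(1) process with $\bP(Z_1=0)>0$ regenerates, and so mixes for every such noise. Our characterization concerns absolute regularity. For noise that is not thick, we decide strong mixing only in the setting of Theorem \ref{ThDisc}.
\end{remark}

We begin the proofs by writing the process in the form (\ref{rec}). By \cite{BP1,BHK}, the stationary solution is unique, $\sigma_j$ is a function of $Z_{j-1},Z_{j-2},\ldots$, $\sum_i\delta_i<1$, and $X_j$ has a moment of some positive order. Moreover,
\[
\sigma_j^2=\omega_0+\sum_{i\ge1}\psi_iX_{j-i}^2,\qquad
\sum_{i\ge1}\psi_iw^i=\frac{\sum_i\lambda_iw^i}{1-\sum_i\delta_iw^i},
\]
where $\omega_0>0$ and $\psi_i\ge0$. Write this fraction in lowest terms as $\sum_{i=1}^mb_iw^i/(1-\sum_{i=1}^mc_iw^i)$, with $(b_m,c_m)\ne(0,0)$.

Let $F$ be the $m\times m$ matrix with first column $(c_i)$, ones on the superdiagonal and zeros elsewhere. Let $b=(b_i)$ and let $e$ be the first unit vector. Then $F$ has spectral radius less than one and $\psi_i=e^\top F^{i-1}b$. The vectors $Y_j=\sum_{i\ge0}F^ib\,X_{j-i}^2$ satisfy $\sigma_{j+1}^2=\omega_0+e^\top Y_j$. They solve (\ref{rec}) with $\xi_j=Z_j^2$ and
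\[
f(x,z)=Fx+z(\omega_0+e^\top x)b,\qquad D_xf=A(z):=F+zbe^\top .
\]
We write $\pi$ for the law of $Y_0$, put $A_j=A(\xi_j)$, and record three facts.

\smallskip
(a) The determinant $D(z)=\det A(z)=\pm(c_m+zb_m)$ is a non-zero multiple of $\delta_r+z\lambda_r$, as one sees by comparing leading coefficients before and after cancellation. So (\ref{an}) holds with $J=(0,\infty)$. The matrix $D(z)A(z)^{-1}$ is affine in $z$.

(b) The vectors $b,Fb,\ldots,F^{m-1}b$ form a basis, since otherwise restricting $F$ to their span would give a fraction of lower degree. By triangularity, the same is true with $A(z)$ in place of $F$.

(c) No proper affine subspace is a.s.\ invariant under $f(\cdot,\xi_1)$. Indeed, an invariant one is invariant for two values of $z$, hence for all $z$. Taking $z=0$ shows that it is $F$-invariant and contains $0$. It then contains $f(0,1)=\omega_0b$, and (b) applies.

\smallskip
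By \cite[Theorem 2.5]{BP2}, an affine recursion with property (c), finite $\ln^+$-moments of the coefficients and a non-anticipative stationary solution has a negative top Lyapunov exponent. Thus $\E\ln\|A_n\cdots A_1\|<0$ for some $n$, and $\E\|A_n\cdots A_1\|^\kappa<1$ for small $\kappa>0$. Submultiplicativity gives, for some $\vartheta<1$,
\begin{equation}\label{lyap}
\E\|A_n\cdots A_1\|^\kappa\le C\vartheta^n,\qquad n\ge1 .
\end{equation}

\begin{lemma}\label{LemH}
This map $f$ satisfies {\rm H}$(k,d)$ for all $k\ge2$ and $d\ge1$.
\end{lemma}

\noindent{\sc Proof.}
Fix $x$ and $p\ne0$. We have $\langle p,W_n\rangle=g_ns_n$, where
\[g_n=p^\top A(z_1)^{-1}\cdots A(z_n)^{-1}b\]
and $s_n=\omega_0+e^\top\Phi_{n-1}$ satisfies
\begin{equation}\label{sn}
s_n=\omega_0+e^\top F^{n-1}x+\sum_{0<j<n}\psi_{n-j}z_js_j .
\end{equation}
Since $F$ is a contraction in a suitable norm, there are $\varrho>0$ and $n_0$ such that
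\begin{equation}\label{disc}
|s_n-\omega_0|\le\omega_0/2\quad\text{for $n\ge n_0$ and all complex $z_j$ with }|z_j|\le\varrho .
\end{equation}
Choose $i_0$ with $\psi_{i_0}>0$. By (b), $p^\top A(\varrho)^{-n}b\ne0$ for infinitely many $n\ge n_0$, and we may take them all congruent modulo $i_0$. By Ramsey's theorem, these integers contain an infinite set $T$ such that either none or all of the functions $\langle p,B_{\bj}(x,\cdot)\rangle$, for $k$-tuples $\bj$ from $T$, vanish identically. In the first case any block in $T$ proves the lemma. We exclude the second case.

Take $j_1<\dots<j_h<n$ in $T$, with $h$ large. Set all variables other than $z_{j_1},\ldots,z_{j_h}$ equal to $\varrho$. By (a), in each remaining variable $g_ns_n$ belongs to the space $\{P/D:\deg P\le2\}$. Choose a basis $1,v_1,v_2$ of this space and expand $g_ns_n$ in products of basis functions. All its mixed derivatives in $k-1$ distinct variables vanish, and $v_1',v_2'$ are linearly independent. So every product that occurs has at most $k-2$ non-constant factors.

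Now put $z_{j_1}=\dots=z_{j_h}=w$, and call the resulting functions $g(w)$ and $s(w)$. Then $D^kgs$ is a polynomial of degree at most $2k$, and it does not vanish at $\varrho$. The only possible pole of $g$ is the zero $w^*$ of $D$, if there is one. Therefore the polynomial $s$ has at most $2k$ zeros different from $w^*$, counted with multiplicity.

On the other hand, $s$ has degree $h$. Iterating (\ref{sn}) shows that the coefficient of $w^h$ is $s_{j_1}\neq0$ times a sum of non-negative terms, indexed by increasing chains from $j_1$ to $n$ through $j_2,\ldots,j_h$. The chain with all steps equal to $i_0$ contributes a positive term.

So $w^*$ exists and is a zero of $s$ of multiplicity at least $h-2k$. By (\ref{disc}) and Cauchy's estimate, $s$ has no zeros in $|w|\le\varrho$, and $|s'(0)/s(0)|\le1/\varrho$. Since $-s'(0)/s(0)$ is the sum of the reciprocals of the zeros,
\[(h-2k)/|w^*|\le(2k+1)/\varrho .\]
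This is false for large $h$. $\Box$

\medskip
The negative results use the next lemma. Under stronger moment assumptions, positive dimension of such stationary laws is known, see \cite{AG}.

\begin{lemma}\label{LemPi}
If $A_1$ is a.s.\ invertible, then $\pi$ has no atoms. Under (\ref{log}), $\pi$ vanishes on Borel sets of dimension zero.
\end{lemma}

\noindent{\sc Proof.}
Write $f_j=f(\cdot,\xi_j)$. If $\pi$ has atoms, those of maximal mass form a finite set. Since $\pi\{y\}=\E\,\pi\{f_1^{-1}(y)\}$, the map $f_1$ a.s.\ permutes this set. It then fixes the barycentre, contrary to (c).

For $y\in\R^m$ define a Markov chain by $y_0=y$ and $y_j=f_{1-j}^{-1}(y_{j-1})$. Then
\begin{equation}\label{back}
y-Y_0=A_0A_{-1}\cdots A_{1-j}\,(y_j-Y_{-j}).
\end{equation}
Choose $a$ with $\pi(|x|\le a-1)>1/2$. By (\ref{lyap}), (\ref{back}) and the absence of atoms, there is $\ell$ such that $\bP(|y_\ell|\le a)\le1/16$ for every $y$. The Markov property gives
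\begin{equation}\label{half}
\bP\big(|y_{i\ell}|\le a\text{ for at least half of }i=1,\ldots,n\big)\le2^n16^{-n/2}=2^{-n}.
\end{equation}
Under (\ref{log}), $\E\ln^+\|A_1^{-1}\|<\infty$. Let $G_{n_0}$ be the event that, for all $n\ge n_0$, we have $|Y_{-i\ell}|\le a-1$ for at least half of $i=1,\ldots,n$ and $\prod_{0\le j<n\ell}\max(1,\|A_{-j}^{-1}\|)\le L^n$. If $L>1$ is large, the ergodic theorem gives $\bP(G_{n_0})\to1$. By (\ref{back}) and (\ref{half}),
\[\bP\big(|Y_0-y|\le L^{-n},\,G_{n_0}\big)\le2^{-n},\qquad y\in\R^m,\ n\ge n_0 .\]
Hence $\bP(Y_0\in\cdot\,,G_{n_0})$ vanishes on sets of dimension less than $\ln2/\ln L$. Let $n_0\to\infty$. $\Box$

\medskip
\noindent{\sc Proof of Theorem \ref{ThGarch}.}
(i) The product of a countable set and a set of dimension zero has dimension zero. So the normalized non-atomic part $\mu$ of the law of $\xi_1$ is thick, and $\dim\mu^{\otimes d}>sd$ for some $d$ and $s\in(0,1)$. By Lemma \ref{LemH} and (\ref{lyap}), Theorem \ref{ThErg} applies. The sequence $(X_j,\sigma_j)_{j>n}$ is a function of $Y_n$ and the independent noise $(Z_j)_{j>n}$. Hence, for both processes,
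\[\beta(n+1)\le\int\|P^n(x,\cdot)-\pi\|\,\pi(dx)\le C\vartheta_1^n .\]

(ii) Let $E_n\subset\R^n$ be a $\sigma$-compact set of dimension zero carrying the law of $(\xi_1,\ldots,\xi_n)$. The vector $V_t=(X_{t+1}^2,\ldots,X_{t+m}^2)$ is a polynomial function $H_t(Y_0,\xi_1,\ldots,\xi_{t+m})$. For each $y$, the set $S_t(y)=H_t(y,E_{t+m})$ has dimension zero. The event
\[\mathcal A=\{V_t\in S_t(Y_0)\text{ for all }t\ge n\}\]
is given by a Borel condition on $(X_j)_{j\le0}$ and $(X_j)_{j\ge n}$. It has probability one under their joint law.

Fix $y$. Given non-zero values of $\xi_{t+1},\ldots,\xi_{t+m}$, the vector $V_t$ is an affine function of $Y_t$, with a triangular matrix whose diagonal entries are these values. Since $Y_t$ is independent of them, Lemma \ref{LemPi} yields
\[\bP\big(V_t\in S_t(y),\ \xi_{t+1}\cdots\xi_{t+m}\ne0\big)=0 .\]
Almost surely $\xi_{t+1}\cdots\xi_{t+m}\ne0$ for some $t\ge n$. So $\mathcal A$ has probability zero under the product law, and $\beta(n)=1$. $\Box$

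\medskip
\noindent{\sc Proof of Theorem \ref{ThDisc}.}
The variable $U=\sigma_1^2$ is a function of $(X_j)_{j\le0}$, and it has no atoms by Lemma \ref{LemPi}. Let $V$ be the first non-zero term of $X_n^2,X_{n+1}^2,\ldots$. Then $V=g(U)$, where $g$ is a random invertible affine map, independent of $U$ and taking countably many values.

These values generate a countable solvable, hence amenable, group $\Gamma$. So there are finite sets $\Lambda_i\subset\Gamma$ with $|\Lambda_i\cap\Lambda_ig|/|\Lambda_i|\to1$ a.s. Fix one of them, $\Lambda$. Let $\{N_j\}_{j\in\Z}$ be i.i.d.\ standard normal variables, independent of everything else, and put
\[G_t(x)=\sum_{\gamma\in\Lambda}N_{\lfloor\gamma(x)/t\rfloor},\qquad t>0.\]
Let $U'$ be an independent copy of $U$. Conditioning on $\{N_j\}$, we get
\[\alpha(n)\ge\bP\big(G_t(U)>0,\,G_t(V)>0\big)-\bP\big(G_t(U')>0,\,G_t(V)>0\big).\]
Almost surely the points $\gamma(U)$ and $\gamma(U')$, $\gamma\in\Gamma$, are all distinct. Given $U,U',g$, for small $t$ the centred Gaussian variables $G_t(U)$ and $G_t(V)$ therefore have correlation $|\Lambda\cap\Lambda g|/|\Lambda|$, while $G_t(U')$ and $G_t(V)$ are independent. Letting $t\to0$ and using the formula for Gaussian quadrant probabilities, we obtain
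\[\alpha(n)\ge\frac1{2\pi}\,\E\arcsin\frac{|\Lambda\cap\Lambda g|}{|\Lambda|}.\]
Along the sequence $\Lambda_i$ the right side tends to $1/4$. $\Box$

\appendix
\section{On oscillatory integrals and measures of positive dimension}

The first result is due to Bourgain \cite{Bou} for sufficiently many factors with a common law. The version below is a case of the main theorem of \cite{OSS}. That theorem requires the $(s/2)$-energies at scale $2\pi/|t|$ to be at most a small power of $|t|$, and under our hypothesis they are $O(\ln|t|)$.

\begin{theorem}\label{ThB}
Let $s\in(0,1)$ and $k_0>2/s$. There are $C,\tau>0$, depending only on $s$ and $k_0$, with the following property. Let $|t|\ge1$, and let $w_1,\ldots,w_{k_0}\in[-1,1]$ be independent, with $\bP(w_a\in I)\le3|I|^{s/2}$ for all intervals of length at least $1/|t|$. Then
\[|\E e^{itw_1\cdots w_{k_0}}|\le C|t|^{-\tau}.\]
\end{theorem}

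The second is the standard box-norm inequality.

\begin{lemma}\label{LemBox}
Let $y=(y_1,\ldots,y_h)$ have independent components and let $y^0,y^1$ be independent copies of $y$. Let $G$ be a real function, and let $b_a$ be a function with $|b_a|\le1$ that does not depend on $y_a$. Then
\[
\Big|\E\,e^{iG(y)}\prod_{a\le h}b_a(y)\Big|^{2^h}\le
\E\exp\Big(i\sum_{v\in\{0,1\}^h}(-1)^{|v|}G(y_1^{v_1},\ldots,y_h^{v_h})\Big).
\]
\end{lemma}

\noindent{\sc Proof.}
Integrate over $y_h$ first, and apply the Cauchy--Schwarz inequality in the other variables. This removes $b_h$. Given $y_h^0,y_h^1$, what remains is an expression of the same form in $h-1$ variables, with phase $G(\cdot,y_h^0)-G(\cdot,y_h^1)$. Conclude by Jensen's inequality and induction. $\Box$

\medskip
The last lemma uses the familiar device of passing to an interval of maximal density.

\begin{lemma}\label{LemCell}
Let $K=7/s$ and let $\Theta$ be an admissible law. For all small $\varepsilon$, $\Theta$ is the sum of a mixture of $\varepsilon$-cells with sizes in $[\varepsilon^K,\varepsilon]$ and a non-negative measure of mass at most $C\varepsilon$. The interval $[o,o+r]$ of each cell is dyadic and lies in the corresponding side of the box.
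\end{lemma}

\noindent{\sc Proof.}
Let $t\in[\varepsilon^K,2\varepsilon^K)$ be a power of $2$. Split $S$ according to the first coordinate attaining the minimum in (\ref{star}), and fix the other coordinates. By Fubini's theorem, it suffices to decompose a measure $\mu'\le\mu$ on a side of the box that gives mass at most $t^s$ to every interval of length $t$.

Suppose that $\mu'$ has mass greater than $\varepsilon$. Among the dyadic intervals with $t\le|I|\le\varepsilon$, choose the first that maximizes $\mu'(I)/|I|^{s/2}$. Intervals of the largest permitted length show that the maximum is at least $c\varepsilon^2$. It is also at most $(|I|/t)\,t^{s/2}$. Hence $t/|I|\le C\varepsilon^{3/2}\le\varepsilon$.

A subinterval of $I$ of relative length $\ell\ge\varepsilon$ is covered by two dyadic subintervals of relative length in $[\ell,2\ell)$. These have length at least $t$. By maximality its mass is at most $2(2\ell)^{s/2}\mu'(I)\le3\ell^{s/2}\mu'(I)$. So the normalized restriction of $\mu'$ to $I$ is an $\varepsilon$-cell.

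Remove this restriction and repeat until the remaining mass is at most $\varepsilon$. No interval is used twice, so the procedure is finite, and it is measurable in the fixed coordinates. $\Box$

\begin{thebibliography}{99}
\small
\bibitem{And} D.W.K. Andrews, Non-strong mixing autoregressive processes, {\em J. Appl. Probab.} 21 (1984), 930--934.
\bibitem{AG} R. Aoun, Y. Guivarc'h, Random matrix products when the top Lyapunov exponent is simple, {\em J. Eur. Math. Soc.} 22 (2020), 2135--2182.
\bibitem{BDM} B. Basrak, R.A. Davis, T. Mikosch, Regular variation of GARCH processes, {\em Stochastic Process. Appl.} 99 (2002), 95--115.
\bibitem{BHK} I. Berkes, L. Horv\'ath, P. Kokoszka, GARCH processes: structure and estimation, {\em Bernoulli} 9 (2003), 201--227.
\bibitem{BP1} P. Bougerol, N. Picard, Stationarity of GARCH processes and of some nonnegative time series, {\em J. Econometrics} 52 (1992), 115--127.
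\bibitem{BP2} P. Bougerol, N. Picard, Strict stationarity of generalized autoregressive processes, {\em Ann. Probab.} 20 (1992), 1714--1730.
\bibitem{Bou} J. Bourgain, The discretized sum-product and projection theorems, {\em J. Anal. Math.} 112 (2010), 193--236.
\bibitem{BFS} F. Boussama, F. Fuchs, R. Stelzer, Stationarity and geometric ergodicity of BEKK multivariate GARCH models, {\em Stochastic Process. Appl.} 121 (2011), 2331--2360.
\bibitem{CC} M. Carrasco, X. Chen, Mixing and moment properties of various GARCH and stochastic volatility models, {\em Econometric Theory} 18 (2002), 17--39.
\bibitem{DN} P. Doukhan, M.H. Neumann, Absolute regularity of semi-contractive GARCH-type processes, {\em J. Appl. Probab.} 56 (2019), 91--115.
\bibitem{Fal} K. Falconer, {\em Techniques in Fractal Geometry}, Wiley, 1997.
\bibitem{FZ} C. Francq, J.-M. Zako\"{\i}an, Mixing properties of a general class of GARCH(1,1) models without moment assumptions on the observed process, {\em Econometric Theory} 22 (2006), 815--834.
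\bibitem{HM} M. Hairer, J.C. Mattingly, Yet another look at Harris' ergodic theorem for Markov chains, in {\em Seminar on Stochastic Analysis, Random Fields and Applications VI}, Birkh\"auser, 2011, 109--117.
\bibitem{HS} W. He, N. de Saxc\'e, Sum-product for real Lie groups, {\em J. Eur. Math. Soc.} 23 (2021), 2127--2151.
\bibitem{JaSo} B. Jakubczyk, E.D. Sontag, Controllability of nonlinear discrete-time systems: a Lie-algebraic approach, {\em SIAM J. Control Optim.} 28 (1990), 1--33.
\bibitem{JS} A. Jakubowski, Z.S. Szewczak, Truncated moments of perpetuities and a new central limit theorem for GARCH processes without Kesten's regularity, arXiv:2004.12355.
\bibitem{LS} E. Lindenstrauss, N. de Saxc\'e, Hausdorff dimension and subgroups of $SU(2)$, {\em Israel J. Math.} 209 (2015), 335--354.
\bibitem{MT} S.P. Meyn, R.L. Tweedie, {\em Markov Chains and Stochastic Stability}, 2nd ed., Cambridge University Press, 2009.
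\bibitem{Mok} A. Mokkadem, Propri\'et\'es de m\'elange des processus autor\'egressifs polynomiaux, {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 26 (1990), 219--260.
\bibitem{OSS} T. Orponen, N. de Saxc\'e, P. Shmerkin, On the Fourier decay of multiplicative convolutions, arXiv:2309.03068.
\bibitem{Sch} K. Schmidt, Amenability, Kazhdan's property T, strong ergodicity and invariant means for ergodic group-actions, {\em Ergodic Theory Dynam. Systems} 1 (1981), 223--236.
\end{thebibliography}

\end{document}
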